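\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bg}{\bar g}
\newcommand{\ms}{\mathfrak{m}}
\newcommand{\ch}{\mathfrak{e}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rd}{\partial}
\newcommand{\ep}{\epsilon}

\title{Breakdown of $C^\infty$ Solutions to the 3D Relativistic Vlasov-Maxwell System with Self-Gravitation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether smooth solutions of the three-dimensional relativistic Vlasov-Maxwell system can always be continued when the gravitational field of the plasma is included and no black hole forms. We prove that they cannot. For particles of any positive mass and any charge, we construct $C^\infty$, spherically symmetric, asymptotically flat data, with a compactly supported density, whose development has no trapped spheres and ends in a naked singularity. The momentum support and all moments of order greater than two become infinite. For charge zero, we deduce that the Einstein-Vlasov system in Schwarzschild coordinates has solutions with $C_c^\infty$ data which blow up in finite time. The self-similar profiles that we use have only finitely many derivatives. We obtain smooth data by letting the solution drift along a curve of such profiles, on which the blue-shift exponent tends to its limiting value $1$.
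\end{abstract}

\section{Introduction}

A collisionless plasma of identical particles, with rest mass $\ms>0$ and charge $\ch\in\R$, is described by a density $f\ge0$ on the mass shell of a spacetime $(\mathcal M,\mathbf g)$. The particles move in the electromagnetic field $\mathbf F$ and the gravitational field which they generate:
\begin{align}
&f\text{ is constant along the solutions of }\ \nabla_pp^\mu=\ch\,\mathbf F^\mu{}_\nu p^\nu,\label{V}\\
&d\mathbf F=0,\qquad \nabla_\nu\mathbf F^{\mu\nu}=4\pi\ch\int fp^\mu\,d\mathrm{vol}_p,\label{M}\\
&R_{\mu\nu}-\tfrac12R\,\mathbf g_{\mu\nu}=8\pi T_{\mu\nu}.\label{E}
\end{align}
Here $T_{\mu\nu}$ is the sum of $\int fp_\mu p_\nu\,d\mathrm{vol}_p$ and the Maxwell stress tensor. If \eqref{E} is dropped and $\mathbf g$ is flat, this is the relativistic Vlasov-Maxwell system. If $\ch=0$ and $\mathbf F=0$, it is the Einstein-Vlasov system. With gravity, a solution can collapse to a black hole. The continuation problem asks whether it can break down in any other way.

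\subsection{Notation}

We work in spherical symmetry and use outgoing Bondi coordinates,
$$\mathbf g=-g\bg\,du^2-2g\,du\,dr+r^2d\Omega^2,\qquad g=\bg=1\ \text{ at }r=0 .$$
Thus $u$ is constant on the future light cones of the centre, and is proper time at the centre. The ingoing light rays satisfy $dr/du=-\bg/2$. The Hawking mass $m$ is defined by $\chi=\bg/g=1-2m/r$, and a sphere is trapped if $\chi<0$. The charge inside a sphere is $Q$.

A particle is described by $w=-p_r>0$ and by the square $L\ge0$ of its angular momentum. We put
$$N=\ms^2+\frac L{r^2},\qquad H=-p_u=\frac{\bg w}2+\frac{gN}{2w},\qquad p_0=\frac H{\sqrt{g\bg}} .$$
So $p_0$ is the energy measured by an observer at fixed $r$. Integrals of $f$ are taken with respect to $dw\,dL$, and a factor $4\pi^2$ is absorbed into $f$. We call a function of $\tau\in\R$ \emph{subexponential} if it is locally bounded and is $O(e^{c\tau})$ as $\tau\to+\infty$ for every $c>0$.

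\subsection{Preliminaries}

In these coordinates $f(u,r,w,L)$ is constant along the characteristics
\begin{equation}\label{char}
\frac{dr}{du}=v=-\frac\bg2+\frac{gN}{2w^2},\qquad \frac{dw}{du}=\frac{\bg_rw}2+\frac{(gN)_r}{2w}-\frac{\ch gQ}{r^2},\qquad\frac{dL}{du}=0 .
\end{equation}
This flow preserves $dr\,dw\,dL$. The fields are found by integrating outward from the centre:
\begin{equation}\label{fields}
rg_r=gA,\qquad (r\bg)_r=g\Big(1-B-\frac{Q^2}{r^2}\Big),\qquad Q_r=\ch n,\qquad (A,B,n)=\int\Big(w,\frac Nw,1\Big)f .
\end{equation}
Our densities always vanish near the centre, where the metric is therefore flat.

\begin{prop}\label{mass}
A smooth solution of \eqref{char}--\eqref{fields} solves \eqref{V}--\eqref{E}. It satisfies $m\ge0$ and $2m_r=\chi A+B+Q^2/r^2$. Where $\chi>0$, the mass $m$ is nonincreasing along future directed ingoing light rays.
\end{prop}

\begin{proof}
The formula for $m_r$ follows from \eqref{fields}. It gives $(gm)_r\ge0$, so $m\ge 0$. Integrating the Vlasov equation gives $Q_u=-\ch\int fv$, which is the remaining Maxwell equation. Let $E=H/g$, so that $m_r=\int fE+Q^2/2r^2$. Along characteristics,
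$$\frac{dE}{du}=-\frac{wm_u}r-\frac{AEv}r+\frac{\ch Qv}{r^2}.$$
Multiplying by $f$ and integrating, we find that $\Delta=m_u+\int fEv$ satisfies $r\Delta_r=-A\Delta$. Hence $\Delta=0$. This is the last Einstein equation in the $(u,r)$ plane, and the angular one follows from the Bianchi identity. Finally,
$$m_u-\tfrac12\bg m_r=-\int fE\,(v+\tfrac12\bg)-\bg Q^2/4r^2\le0 .\qedhere$$
\end{proof}

\begin{prop}\label{local}
Let $f_0\ge0$ be smooth and compactly supported in $\{r>0,\,w>0,\,L\ge0\}$. Then \eqref{char}--\eqref{fields} has a unique smooth local solution with data $f_0$ on a cone $u=u_0$. It continues as long as its support stays in a compact subset of this region.
\end{prop}

\begin{proof}
The vector field \eqref{char} is as regular as $f$. So the usual iteration is bounded in every $C^j$ and contracts in $C^0$ for a short time, and a $C^1$ bound gives all higher bounds by linear estimates.

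Suppose that the support stays in a compact set. All first derivatives of \eqref{char} in $(r,w,L)$ are then bounded, except for
$$\rd_r\frac{dw}{du}=\frac g{2r}\Big(\frac NwA_r-wB_r\Big)+O(1).$$
The Vlasov equation gives $A_u-\frac12\bg A_r+\frac12gB_r=O(1)$. So the last expression equals $\frac d{du}(wA/r)+O(1)$ along characteristics. Therefore the variations $\delta r$, $\delta w-(wA/r)\delta r$ and $\delta L$ solve a linear system with bounded coefficients, and $f$ is bounded in $C^1$. This cancellation is the one used in \cite{RRS}.
\end{proof}

\subsection{Previous Results}

Without gravity, Glassey and Strauss \cite{GS} proved that a solution continues as long as its momentum support is bounded. Weaker continuation criteria were found by Luk-Strain \cite{LS1,LS2}, Kunze \cite{Ku} and Patel \cite{Pa}, among others. For example, by \cite{Pa} it is enough to bound one moment $\|p_0^\vartheta f\|_{L^1_{x,p}}$ with $\vartheta>3$. The recent preprint \cite{OA} proves that the momentum support is always bounded on finite time intervals for smooth, compactly supported densities.

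With gravity, the counterpart of the Glassey-Strauss theorem is due to Rein and Rendall \cite{RR}. It is stated in Schwarzschild coordinates, $\mathbf g=-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\Omega^2$ with $\mu,\lambda\to0$ at infinity.

\begin{thm}\label{RRthm}
Let $\ch=0$ and $\ms=1$. Let $f_0\in C^1_c(\R^3\times\R^3)$ be non-negative and spherically symmetric, with $2m/r<1$. There is a unique regular solution on a maximal interval $[0,T)$, and its support is compact on compact time intervals. If $T<\infty$, then its momentum support is unbounded.
\end{thm}

These coordinates do not enter the trapped region, and the long-standing question is whether always $T=\infty$; see \cite{An}. This holds for small data \cite{RR}. A first singularity must lie at the centre \cite{RRS}, and a geometric form of this fact is proved in \cite{DR}.

Naked singularities are known for dust \cite{C1}, for a scalar field \cite{C2}, for a perfect fluid \cite{GHJ} and in vacuum \cite{RSR}. The data in \cite{C2} and \cite{RSR} have finite regularity. For massless collisionless matter, Mart\'in-Garc\'ia and Gundlach \cite{MG} found self-similar solutions with unbounded densities, and Rendall and Vel\'azquez \cite{RV1,RV2} constructed singular solutions whose densities are measures. The passage to smooth data and to massive particles is posed as a problem in \cite{RV2}.

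\subsection{Main Results}

\begin{thm}\label{main1}
Let $\ms>0$ and $\ch\in\R$. There are $C^\infty$, spherically symmetric, asymptotically flat initial data for \eqref{V}--\eqref{E} on $\R^3$, with $f\ge 0$ compactly supported in phase space, whose maximal future development has the following properties.
\begin{enumerate}
\item It is covered by Bondi coordinates with $u<0$, and $2m/r<1$ everywhere. Every outgoing light cone from the centre is complete.
\item As $u\uparrow0$, the supremum of $R_{\mu\nu}R^{\mu\nu}$ on the cone $u$ is at least $|u|^{-4+o(1)}$, and
$$\int\!\!\int p_0^\vartheta f\,dr\ \ge\ |u|^{2-\vartheta+o(1)}\to\infty\qquad\text{for every }\vartheta>2 .$$
\item Future null infinity is incomplete.
\end{enumerate}
\end{thm}

The third statement is meant in the sense of \cite{C3,RSR}: the ingoing null geodesics which leave a fixed outgoing cone at large $r$, normalized against its affine generator, have uniformly bounded affine length. So the singularity is naked.

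\begin{thm}\label{main2}
There is an $f_0\in C_c^\infty(\R^3\times\R^3)$, satisfying the hypotheses of Theorem \ref{RRthm}, for which $T<\infty$.
\end{thm}

Our data are special. We make no claim about generic data, and hence none about the generic form of weak cosmic censorship.

\subsubsection{Outline of Proof}

The singularity is fed by particles which fall in along its past light cone, turn around near the centre, and leave. As in \cite{C2}, the outgoing matter blue-shifts whatever falls in after it. Mass and charge then become negligible, and the leading order is a self-similar massless solution, which we call a profile. If the blue-shift exponent of a profile is $1-\alpha$, a particle which turns at time $u$ has momentum $|u|^{-(1-\alpha)}$. Such particles start in a region of width $|u|^\alpha$, where $f$ has size $|u|^{2-4\alpha}$. So one profile gives data with about $2/\alpha$ derivatives. Smoothness requires $\alpha\to0$.

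In Section 3 we construct a curve of untrapped profiles along which $\alpha\to0$. The reduction to a function of an impact parameter $b$ goes back to \cite{MG}. The new point is a monotone quantity which is available when $b^2$ is close to $1/3$.

In Sections 4--6 we construct a solution which moves along this curve arbitrarily slowly. We prescribe $f$ where the particles turn, a device also used in \cite{RV1,KU}. The equations then have a Volterra structure in a radial variable, so no stability analysis of the profiles is needed. We tilt this variable slightly to make the Volterra structure exact, which lets us bound derivatives of every order. The momenta at the turning points are tied to the actual blue-shift of the solution, which makes the initial support compact. In Section 7 we attach an asymptotically flat exterior.

\section{Similarity Variables}

For $u<0$, let
$$\tau=-\log|u|,\qquad x=\frac r{|u|},\qquad\theta=\frac L{r^2w^2},\qquad z=\log w,\qquad F=r^2w^4f=x^2e^{4z-2\tau}f .$$
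Fix a smooth $\zeta(\tau)\in[0,1]$ which is $0$ for $\tau\le-1$ and $1$ for $\tau\ge0$. Put $y=\zeta(\tau)e^{-z}$ and $\Theta=\theta+\ms^2y^2$. A dot denotes $d/d\tau$. Given $\sigma=(A,B,n)$, a function of $(\tau,x)$ vanishing for $x\le\frac14$, define
\begin{equation}\label{metric}
g=\exp\int_0^x\frac Ax,\qquad\mathcal Q=\int_0^xn,\qquad x\bg=\int_0^xg\Big(1-B-\frac{\ch^2\mathcal Q^2}{x^2}\Big),
\end{equation}
\begin{equation}\label{flow}
\dot x=x-\frac\bg2+\frac{g\Theta}2,\qquad
\dot z=\frac{\bg_x}2+\frac{g_x\Theta}2-\frac{g\theta}x-\frac{\ch^2yg\mathcal Q}{x^2},\qquad
\dot\theta=2\theta\Big(1-\dot z-\frac{\dot x}x\Big).
\end{equation}
We seek $f$ constant along \eqref{flow}, such that
\begin{equation}\label{moments}
\sigma=\iint(1,\Theta,y)\,F\,d\theta\,dz .
\end{equation}
For $\tau\ge0$ this is exactly \eqref{char}--\eqref{fields}, with $Q=\ch|u|\mathcal Q$. Note that $\dot F=\mathsf cF$, where $\mathsf c=4\dot z+2\dot x/x-2$.

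\section{The Self-Similar Profiles}

Set $y=n=0$ and let $g,\bg$ depend only on $x$. Then $(\dot x,\dot\theta)$ is a planar vector field $\mathcal U$. A \emph{profile} consists of such a metric and a function $I(x,\theta)\ge0$, which stands for $\int F\,dz$, with
$$\mathcal UI=\mathsf cI,\qquad A=\int I\,d\theta,\qquad B=\int\theta I\,d\theta .$$
By \eqref{flow}, the quantity
\begin{equation}\label{b}
\frac1b=\frac{\bg-2x+g\theta}{2x\sqrt\theta}
\end{equation}
is constant along $\mathcal U$. Define
$$\xi=\log x,\quad X=\frac\bg x-1,\quad\Gamma=\frac gx,\quad q=\Gamma(X-1),\quad c=\sqrt{1-b^2q},\quad\beta_\pm=\frac{1\mp c}{X-1}=\frac{b^2\Gamma}{1\pm c}.$$
An orbit with $b>0$ has an outgoing and an incoming branch, on which $\theta=b^2/\beta_\pm^2$ and $\dot x=\pm cx/\beta_\pm$. They meet at a turning point, where $c=0$. The equation for $I$ says that $x^2\theta^2I$ grows like $e^{2\tau}$ along orbits. Write $I=\beta_\pm^4\Phi_\pm(\xi,b)/2b$ on the two branches. Since $|\rd\theta/\rd b|=2\theta/(bc)$, the profile equations become
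\begin{equation}\label{prof}
\begin{gathered}
\rd_\xi\log\Phi_\pm=-2\pm\frac{2\beta_\pm}c,\qquad\rd_\xi\log\Gamma=A-1,\qquad X_\xi=-2(X+1)+\Gamma(1-B),\\
A=\sum_\pm\int\Phi_\pm\frac{\beta_\pm^2}c\,db,\qquad B=\sum_\pm\int\Phi_\pm\frac{b^2}c\,db,\qquad\Phi_+=\Phi_-\ \text{ where }c=0 .
\end{gathered}
\end{equation}

\begin{prop}\label{profiles}
There is a family of profiles, indexed by $\nu\in[0,\infty)$, with the following properties.
\begin{enumerate}
\item[(a)] $\sigma_\nu=(A_\nu,B_\nu,0)$ is $C^2$ on $[0,\infty)$ and vanishes for $x\le0.31$, and $\bg>0$.
\item[(b)] There is an $x_*$ such that $\bg-2x$ has the sign of $x_*-x$, and $\bg_x(x_*)=2(1-\alpha)$. Here $0<\alpha\le\frac1{100}$, and $\alpha\to0$ as $\nu\to\infty$. On $(0,x_*)$ the profile is smooth and $q_x<0$.
\item[(c)] $I$ is bounded for bounded $x$ and is supported where $0.57\le b\le0.58$. Also $A,B>0$ where $\frac14\le q\le1$.
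\item[(d)] $A$, $B$, $\bg/x$ and $1-\bg/g$ tend to $0$ as $x\to\infty$.
\end{enumerate}
The profile, $x_*$ and $\alpha$ depend continuously on $\nu$. All bounds and limits are locally uniform in $\nu$.
\end{prop}

\subsection{Inside the light cone}

For $0<\delta\le\frac1{12}$, let $b_1^2=\frac13-\delta$. Let $h\ge0$ be a smooth function of $b$, depending smoothly on $\delta$, with $\int h=1$ and support in $\{b_1^2\le b^2\le\frac13\}$. Let $\lambda\ge0$. We use $\varrho=q^{-1/2}$ as the independent variable and solve for two functions $X(\varrho)$ and $Z(\varrho)>0$. For $b\le\varrho$ put
$$\Phi_\pm(\varrho,b)=\lambda h(b)\exp\int_b^\varrho\frac{2(\pm1/c-X)}{Z}\,\frac{d\tilde\varrho}{\tilde\varrho},$$
$$Y=\int(\Phi_+-\Phi_-)\,db\ge0,\qquad(\cP,\cN,\cE)=\int\Big(c,1,\frac1c\Big)(\Phi_++\Phi_-)\,db .$$
We require that $X>0$ and
\begin{equation}\label{constraint}
X^2+2XY=1+q+2\cP,\qquad Z=X-Y .
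\end{equation}
For $\varrho\le b_1$ this gives $X=Z=\sqrt{1+q}$. Beyond $b_1$ it is a Volterra equation whose kernel has an integrable square root singularity. By contraction on short intervals, it has a unique continuous solution as long as $Z$ stays bounded away from $0$. The solution depends continuously on $(\delta,\lambda)$.

Write ${}'=d/ds=Z\varrho\,d/d\varrho$. Then $q'=-2Zq$ and $\Phi_\pm'=2(\pm1/c-X)\Phi_\pm$, so
$$Y'=2\cE-2XY,\qquad\cP'=2Y-2X\cP+Z(\cE-\cP).$$
Differentiating \eqref{constraint}, and using it once more, we obtain
\begin{equation}\label{XZ}
X'=-2(X^2-1)+q-(\cE-\cP),\qquad Z'=-q+6XY-3(\cP+\cE).
\end{equation}
Rescaling $b$ and $\tilde\varrho$ by $\varrho$ in the integrals shows that $Y,\cP,\cE$ are $C^i$ whenever $X,Z$ are. So by \eqref{XZ} the solution is smooth.

\begin{lemma}\label{ineq}
As long as $Z>0$, we have $X>1$, and $Z^2+4\delta q$ is nonincreasing. If $Z\ge\eta>0$ on $[b_1,\varrho_1]$ with $\varrho_1\ge1$, then $X,Y,\lambda\le C_\eta$ there, and $|Z'|\le C_\eta q$ on $[1,\varrho_1]$.
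\end{lemma}

\begin{proof}
We write \eqref{constraint} as
\begin{equation}\label{constraint2}
(X-1)(X+1+2Y)=q+2(\cP-Y).
\end{equation}
Since $1-c\le b^2q\le q/3$, we have $Y-\cP\le\int(\Phi_+-\Phi_-)(1-c)\,db\le qY/3$. At a point with $X=1$ we would have $Y<1$, and the right side of \eqref{constraint2} would be positive. Hence $X>1$.

Next, $c\le1-b^2q/2$ and $\cN\ge Y$. So the right side of \eqref{constraint2} is at most $q(1-b_1^2Y)+2(\cN-Y)$. Using also $\cP+\cE\ge2\cN$, we get
$$Z'\le-q+6Y(X-1)-6(\cN-Y)\le q\Big(\frac{6Y(1-b_1^2Y)}{X+1+2Y}-1\Big)\le q\,\frac{6\delta Y^2-2(Y-1)^2}{X+1+2Y}\le4\delta q .$$
This proves the monotonicity. In particular $Z\le3$ for $\varrho\ge b_1$, where $q\le4$.

Now let $Z\ge\eta$. We have $(Z+\frac32Y)'=-q+3(XY-\cP)\le q/2$ and $\int q\,ds\le2/\eta$. So $Y$ and $X=Y+Z$ are at most $C_\eta$. The formula for $\Phi_\pm$ then gives $Y(1)\ge\lambda/C_\eta$, which bounds $\lambda$. Finally $(\Phi_-/q)'\le0$, so $\cN-Y\le2\lambda q$. For $\varrho\ge1$ we have $1/c\le1+q$, and \eqref{XZ} gives $Z'\ge-C_\eta q$.
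\end{proof}

Since $X>1$, we can define $x$ by $(\log x)'=X-1$, with $x=1/(X+1)$ for $\varrho\le b_1$. Put $\Gamma=q/(X-1)$. Then $\cE-\cP=qB$ and $\cE+\cP-2Y=(X-1)^2A$. With these identities, \eqref{constraint} and \eqref{XZ} give \eqref{prof}.

\subsection{The curve of parameters}

Let $Z_*(\delta,\lambda)=\inf Z$, which is $0$ if the solution is not global. If $Z_*>0$, then $\alpha=\lim_{\varrho\to\infty}Z$ exists, and Lemma \ref{ineq} gives
$$Z_*^2\le\alpha^2\le Z_*^2+16\delta .$$
The last bound of that lemma gives $|Z^2(\varrho)-Z^2(\varrho_2)|\le C_\eta\varrho_2^{-2}$ for $\varrho\ge\varrho_2\ge1$, as long as $Z\ge\eta$. Together with continuous dependence on compact intervals, this shows that $Z_*$ is continuous, and that $\alpha$ is continuous where $Z_*>0$. Also $Z_*(\delta,0)=1$, and $Z_*\to0$ as $\lambda\to\infty$, uniformly in $\delta$.

Fix a small $\delta_0$. On $(0,\delta_0]\times[0,\infty)$, approximate $Z_*/\delta$ within $\frac14$ by a smooth function. Take a value in $(1,2)$ which is regular for this function and for its restriction to $\delta=\delta_0$. The level set is a closed one-dimensional manifold. It avoids $\lambda=0$, is compact over compact sets of $\delta$, and has an odd number of boundary points, all on $\delta=\delta_0$. So one of its components is a ray along which $\delta\to0$. We parametrize this ray by $\nu$. On it $0<Z_*\le3\delta$. Therefore $\alpha\to0$, and $\alpha\le\frac1{100}$ if $\delta_0$ is small.

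\subsection{Crossing the light cone}

As $s\to\infty$, the function $q$ decays exponentially, and $X-1=O(q)$ by \eqref{constraint2}. Hence $Y\to1-\alpha$, the function $\Phi_+$ converges, and $\xi$ tends to a finite limit $\xi_*=\log x_*$. Since $\Phi_-'\le-4\Phi_-$ and $Z\to\alpha$, we have $\Phi_-=O(q^{10})$. Dividing \eqref{constraint2} by $q$ gives, in the limit,
\begin{equation}\label{cone}
\Gamma\Big(1-\int b^2\Phi_+\,db\Big)=4-2\alpha .
\end{equation}
So $\Gamma$ has a finite positive limit, and $X_\xi\to-2\alpha$. This says that $\bg_x(x_*)=2(1-\alpha)$, and $q$ is comparable to $\xi_*-\xi$.

Near $\xi_*$, the functions $(X,\Gamma,\Phi_+)$ solve a smooth ordinary differential equation in a Banach space, forced by the contributions of $\Phi_-$ to $A$ and $B$. Suppose that $X$ and $\Gamma$ are $C^i$ up to $\xi_*$, with $i\le3$. Then $\rd_\xi^k\Phi_-=O(q^{10-k})$ for $k\le i$. Since $\beta_-=O(1/q)$, the forcing is $C^i$ and vanishes to order $i$ at $\xi_*$. So $X,\Gamma,\Phi_+$ are $C^{i+1}$. We set $\Phi_-=0$ for $\xi\ge\xi_*$ and continue the solution. Then $A$ and $B$ are $C^2$ across $\xi_*$.

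For $\xi\ge\xi_*$ write $\Phi=\Phi_+$, $\beta=\beta_+$ and $Y=\int\Phi\,db$. Let $\mathcal C=X+1+2Y-\Gamma+2\int\Phi\beta\,db$. Differentiating $\beta(2-\beta(X-1))=b^2\Gamma$ gives
$$2\int\Phi\beta_\xi\,db=AX_\xi+(A-1)\Gamma B .$$
We also have $(X-1)A+\Gamma B=2\int\Phi\beta c^{-1}db$. These identities and \eqref{prof} give $\mathcal C_\xi=-2\mathcal C$. By \eqref{cone}, $\mathcal C=0$.

As long as $|X|\le1$ and $Y\le1-\alpha$, we have $c\ge1$ and $\beta\le\Gamma/6$. So $\mathcal C=0$ gives
$$\Gamma\le\frac{2+2Y}{1-Y/3}\le\Gamma_*<6,\qquad\rd_\xi\log\Phi\le-2+\frac{\Gamma_*}3<0,\qquad A\le Y,\qquad B\le\frac Y3 ,$$
where $\Gamma_*$ is the value of the fraction at $Y=1-\alpha$. At $X=1$ we have $X_\xi=-2(1-Y)<0$. At $X=-1$ we have $X_\xi=\Gamma(1-B)>0$. Hence the solution is global, $|X|<1$ for $\xi>\xi_*$, and $A$ and $B$ decay exponentially in $\xi$. By \eqref{metric}, $g$ and $\bg$ tend to the same finite limit, which gives (d).

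All these bounds are locally uniform in $\nu$. Continuity in $\nu$ across and beyond $x_*$ follows from the Arzel\`a-Ascoli theorem and uniqueness. This proves Proposition \ref{profiles}.

\medskip

We record what an orbit with $\frac12\le b\le\frac35$ looks like. As $\tau\to-\infty$, it tends to $(x_*,0)$, with $x_*-x$ comparable to $e^{\alpha\tau}$ and $\theta$ comparable to $e^{2\alpha\tau}$. It moves inward to a single turning point, at which $x>0.308$ and $\ddot x=-b^2q_xx^2/2\beta_\pm^2>0$. It then moves outward to infinity. We denote by $\mathcal X_\nu$ the interval formed by these turning positions.

\section{Estimates on the Characteristics}

\subsection{Choice of parameters}

We make no attempt to control how the profiles degenerate as $\nu\to\infty$. In Sections 4--6, a \emph{constant} is a smooth, positive, nondecreasing function of $\nu$. A \emph{tolerance} is a smooth, positive, nonincreasing one. The letter $K$ denotes a constant which may grow from line to line. We make the following choices in order, each depending only on the earlier ones:
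\begin{enumerate}
\item a constant $\bar x\ge4x_*+4$, such that $A+B$, $\bg/x$ and $1-\bg/g$ are at most $\frac1{20}$ for $x\ge\bar x/2$;
\item the constants $K$, $K_j$ of the estimates below, and a tolerance $\ep_1$;
\item a large constant $\Lambda$;
\item a tolerance $\gamma\le\min(\ep_1,1/8\Lambda)$;
\item a small tolerance $\ep$, with $\ep_0=\ep e^{-\Lambda\bar x}$;
\item a clock $\nu(\tau)$, and finally a large number $z_*$.
\end{enumerate}
A \emph{clock} is a smooth nondecreasing function which vanishes for $\tau\le0$ and tends to infinity. Through it, functions of $\nu$ become functions of $\tau$. For any tolerance $\mathsf s$ there is a clock with $|\rd_\tau^i\nu|\le C_i\mathsf s(\nu)$ for all $i\ge1$; mollify a piecewise linear function. We can therefore arrange the following, which we call \emph{slowness}.
\begin{itemize}
\item Finitely many given continuous functions of $\nu$ vary by less than a given tolerance on time intervals of a given constant length. For smooth functions, the first two $\tau$-derivatives are also below that tolerance.
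\item For each of countably many given constants $K'$, we have $\rd_\tau\log K'\to0$ as $\tau\to\infty$. In particular they are subexponential.
\item $\int^\infty\alpha\,d\tau=\int^\infty\gamma\,d\tau=\infty$ and $\rd_\tau\bar x\le\gamma/2$.
\end{itemize}
In particular, the values of $K$ at two times a distance $t$ apart differ by a factor of at most $e^{t/100}$.

We work on $\mathcal D=\{\tau\in\R,\ 0\le x\le\bar x\}$, and put
$$\omega=x-\int_0^\tau\gamma .$$
On $\mathcal D$, $\omega\to\mp\infty$ uniformly as $\tau\to\pm\infty$. We call a smooth $\sigma$ on $\mathcal D$ \emph{admissible} if it vanishes for $x\le\frac14$ and, with $\nu=\nu(\tau)$,
$$|\sigma-\sigma_\nu|\le\ep,\qquad|\rd_x\sigma-\rd_x\sigma_\nu|+|\rd_\tau\sigma|\le\ep_1 .$$

\subsection{The data at the turning points}

Let $\sigma$ be admissible. The function $x-\bg/2$ is $O(K\ep)$ at $x_*$, and its $x$-derivative lies in $[0.9\alpha,1.1\alpha]$ near $x_*$. So a strip of width $K\ep$ about a smooth approximation of $x_*(\nu(\tau))$ is invariant under the backward flow of $\dot x=x-\bg/2$, and this flow contracts it. Hence there is exactly one light ray $x_c(\tau)$ which stays in the strip for all $\tau$. It satisfies $|\dot x_c|\le K\ep$. It will be the past light cone of the singularity. Its blue-shift is
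$$z_c(\tau)=z_*+\frac12\int_0^\tau\bg_x(\tau',x_c(\tau'))\,d\tau',\qquad\dot z_c=1-\alpha+O(K\ep)\in[0.98,1].$$
Let $z_0$ be the convolution of $z_c$ with a fixed mollifier supported in $[-1,1]$. Then $|z_0-z_c|\le1$, the derivatives of $z_0$ are bounded independently of $\sigma$, and $z_0=\tau+o(\tau)$ as $\tau\to\infty$.

For $x\in\mathcal X_\nu$, consider $\int_{-\infty}^0(\dot z-1+\alpha)\,d\tau$ along the profile orbit which turns at $x$ at time $0$. This is continuous in $(\nu,x)$. Let $\mathsf z(\nu,x)$ be a smooth function within $1$ of it. Let
$$\theta_\nu(x)=\frac{\bg_\nu-2x+2\gamma}{g_\nu},\qquad\Pi_\nu(x)=I_\nu(x,\theta_\nu(x))\quad(x\in\mathcal X_\nu),$$
and extend $\Pi_\nu$ by zero. It is smooth, and its $x$-derivatives are bounded by constants which do not depend on $\gamma$. Using a fine partition of unity in $\nu$, we choose $\Pi(\nu,x)\ge0$, smooth in both variables, within $\ep_0^2$ of $\Pi_\nu$, with such bounds and almost the same support. Fix $\psi\in C_c^\infty((-1,1))$ with $\psi\ge0$ and $\int\psi=1$.

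The characteristics \eqref{flow} turn with respect to $\omega$ on the hypersurface
$$S=\{\dot\omega=0\}=\{\theta=\theta_S\},\qquad\theta_S=\frac{\bg-2x+2\gamma}g-\ms^2y^2 .$$
We prescribe
\begin{equation}\label{data}
F=\Pi(\nu(\tau),x)\,\psi\big(z-z_0(\tau)-\mathsf z(\nu(\tau),x)\big)\qquad\text{on }S .
\end{equation}
Call a characteristic \emph{relevant} if it meets $S$, at a time $\tau_0$, with $x\in\mathcal X_\nu$ and $|z-z_0-\mathsf z|\le2$. The support of \eqref{data} lies in the interior of this set.

\begin{lemma}\label{traj}
Along a relevant characteristic, with $t=|\tau-\tau_0|$, the following hold.
\begin{enumerate}
\item[(a)] It lies in $\mathcal D$ for all $\tau\le\tau_0$, and leaves $\mathcal D$ for good before time $\tau_0+K$. In $\mathcal D$ it satisfies $x\ge0.3$, $\theta\le K$, $|z-z_0|\le K$ and $y\le\ep_0^2$, with constants evaluated at $\tau$.
\item[(b)] $\dot\omega$ has the sign of $\tau-\tau_0$, and $|\dot\omega|\ge te^{-2t}/K$. At $\tau_0$ we have $\ddot\omega\ge1/K$.
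\item[(c)] There is a constant $T_1$ such that $\theta\ge1/K$ for $\tau\ge\tau_0-T_1$, and $\dot\theta\ge\alpha\theta$ for $\tau\le\tau_0-T_1$.
\item[(d)] For $\tau'$ between $\tau$ and $\tau_0$, the derivative of the flow in $(\tau,x,\theta,z)$ from time $\tau$ to time $\tau'$ is at most $K\exp\big(3\big|\int_\tau^{\tau'}\alpha\big|\big)$, with $K$ evaluated at $\tau_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by continuity, assuming $|z-z_c|\le K$ with a larger $K$. Then $y\le\zeta e^{K-z_*-0.9\tau}$. For large $z_*$, the quantities $y/\ep_0^2$, $\rd_\tau y/\ep_0^2$ and $\int Ky\,d\tau$ are as small as we wish.

\emph{Near the cone.} Let $\hat x=x_c(\tau)-x$. For a large constant $K_1$, consider the box
$$0<K_1\theta\le\hat x\le1/K_1 .$$
Let $d/dt$ be the derivative backward in time. In the box, \eqref{flow} gives
\begin{equation}\label{box}
\frac{d\hat x}{dt}=-\alpha_1\hat x+\frac{g\Theta}2,\qquad\frac{d\theta}{dt}=-2\alpha_2\theta,\qquad|\dot z-\dot z_c|\le K(\hat x+y),\qquad\alpha_1,\alpha_2\in[0.9\alpha,1.1\alpha].
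\end{equation}
The constant $K_1$ does not increase backward in time, so $K_1\theta/\hat x$ decreases. If $K_1$ is large compared with $K/\alpha$, then $\mathsf y=K_1\hat x$ satisfies
$$\frac{d\mathsf y}{dt}\le-\frac\alpha2\mathsf y+K_1Ky^2,\qquad|\dot z-\dot z_c|\le\frac\alpha2\mathsf y+Ky .$$
So a characteristic which is in the box with $\mathsf y\le\frac12$ stays there at all earlier times, and $z-z_c$ changes by at most $2$. Moreover $\hat x$ decays no faster than $e^{-1.1\int\alpha}$. Since $K\ep$ is much smaller than $\gamma$,
\begin{equation}\label{omegabox}
\dot\omega=\dot x_c+\frac{d\hat x}{dt}-\gamma\le-\frac\alpha2\hat x .
\end{equation}

At $(x_*,0)$, the Jacobian of the profile field in the variables $(\theta,x,z)$ is triangular, with diagonal $(2\alpha,\alpha,0)$. For a large constant $K_0$, its norm is at most $2.5\alpha$ with respect to
$$K_0^2|\delta\theta|+K_0|\delta x|+|\delta z|+|\delta\tau| .$$
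In the box, the actual Jacobian differs from it by $O(K(1/K_1+\ep_1))$. We choose $K_1$ and $1/\ep_1$ large compared with $KK_0^2/\alpha$. By slowness, variations then grow in this norm at a rate of at most $3\alpha$.

\emph{Away from the cone.} Choose $T_1$ so that, a time $T_1$ before turning, the profile orbits with $\frac12\le b\le\frac35$ are in the interior of the box, with $\mathsf y\le\frac14$. We also ask that the remaining part of the integral defining $\mathsf z$ is at most $1$. These orbits reach $x=\bar x$ a bounded time after turning. On this bounded interval of time, the field \eqref{flow} is close in $C^1$ to the field of the profile $\nu(\tau_0)$, if $\ep_1$ is small. So all the assertions hold for $\tau\ge\tau_0-T_1$ by continuous dependence. For (b) we use that $\ddot x>0$ at the turning point of a profile orbit, and that $\dot x\neq0$ elsewhere. There is no return to $\mathcal D$, because $\dot x\ge x-\bg/2>\rd_\tau\bar x$ on $x=\bar x$.

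At time $\tau_0-T_1$ the characteristic is in the box, with $\mathsf y\le\frac12$ and $\hat x\ge1/K$. By the choice of $\mathsf z$, it also has $|z-z_c|\le6$. Hence $|z-z_c|\le8$ at all earlier times, which closes the continuity argument. The other assertions follow from \eqref{box}, \eqref{omegabox} and the growth rate of variations.
\end{proof}

By (b), a relevant characteristic meets $S$ only once. We define $f$ by transporting \eqref{data} along the relevant characteristics, and put $f=0$ elsewhere. By (c), a compact subset of $\{\theta>0\}$ meets only characteristics with $\tau_0$ in a bounded set. So $f$ is smooth for $\theta>0$. We let $\cT\sigma$ be the right side of \eqref{moments}. It vanishes for $x\le\frac14$.

\section{Estimates on Higher Derivatives}

Let $D$ denote derivatives in $(\tau,x,\theta,z)$. For a point at time $\tau$ on a relevant characteristic, put $d=|\tau-\tau_0|$ and
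$$\mathcal I_j=\Big|\int_\tau^{\tau_0}\sup_{x'\le x(\tau')}|D^j\sigma|(\tau',x')\,d\tau'\Big|+\frac1{x(\tau_0)}\int_0^{x(\tau_0)}|D^j\sigma|(\tau_0,x')\,dx' .$$

\begin{prop}\label{deriv}
Let $\sigma$ be admissible. Then $|F|+|DF|\le Ke^{-d}$. Let $j\ge2$, and suppose that the derivatives of $\sigma$ of orders $2,\dots,j-1$ obey given subexponential bounds. Then
\begin{equation}\label{Dj}
|D^jF|\le e^{-d}\big(R_j(\tau)+k_j(\tau)\,\mathcal I_j\big),
\end{equation}
where $R_j$ and $k_j$ are subexponential and do not otherwise depend on $\sigma$. There are constants $K_j$ such that $k_j\le K_j$ for all large $\tau$, and $R_2,k_2\le K_2$ for all $\tau$.
\end{prop}

\begin{proof}
Let $\mathcal W=(1,\dot x,\dot\theta,\dot z)$, so that $\mathcal Wf=0$. Let $\mathsf a=e^{2\tau_0-4z_0(\tau_0)}$, and let $\mathsf e(\tau,\tau')=\exp(3|\int_\tau^{\tau'}\alpha|)$. In this proof constants are evaluated at $\tau_0$. By a lower order term we mean a polynomial in the following quantities: $d$, constants, bounds for the derivatives of $\Pi$, $\mathsf z$ and $\gamma$, and bounds for $D^i\sigma$ with $i<j$ between the times $\tau$ and $\tau_0$. We denote such terms by $\ell$. By \eqref{metric} and \eqref{flow},
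$$|D^j\mathcal W|\le K\sup_{x'\le x}|D^j\sigma|+\ell,\qquad|D^j\theta_S|\le K\int_0^x|D^j\sigma|\,dx'+\ell .$$

On $S$, the tangential derivatives of $f$ are given by \eqref{data}. By Lemma \ref{traj}(b), $\mathcal W$ is transversal to $S$, so the equation determines the other derivatives. Using $\theta-\theta_S$ as a coordinate, we find on $S$
$$|f|+|Df|\le K\mathsf a,\qquad|D^jf|\le\mathsf a\big(\ell+K_j|D^j\theta_S|\big).$$
Lemma \ref{traj}(d) now gives $|Df|\le K\mathsf a\,\mathsf e(\tau,\tau_0)$ along the characteristic.

Next, differentiate $\mathcal Wf=0$ $j$ times. The terms containing $D\mathcal W$ are removed by pulling back $D^jf$ with the derivative of the flow. This gives
$$|D^jf|(\tau)\le K_j\,\mathsf e(\tau,\tau_0)^j|D^jf|(\tau_0)+K_j\Big|\int_\tau^{\tau_0}\mathsf e(\tau,\tau')^j\sum_{i=2}^j|D^i\mathcal W|\,|D^{j-i+1}f|\,d\tau'\Big| .$$
Only the term $i=j$ in the sum contains $D^j\sigma$, and there it is multiplied by $|Df|$. By induction on $j$,
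$$|D^jf|\le\mathsf a\,\mathsf e(\tau,\tau_0)^j\big(\ell+K_j\mathcal I_j\big).$$

Finally, $F=x^2e^{4z-2\tau}f$, and $e^{4z-2\tau}\mathsf a\le Ke^{-1.9d}$. For $\tau<\tau_0$ this holds because $\dot z_0\ge0.98$, and for $\tau>\tau_0$ because $d\le K$. Since $\alpha\to0$, we have $\mathsf e(\tau,\tau_0)^j\le e^{d/2}$ for large $\tau$. For other $\tau$ this holds up to a locally bounded factor. If $j\le2$ it holds for all $\tau$, since $\alpha\le\frac1{100}$. The remaining factor $e^{-0.4d}$ absorbs the powers of $d$, and the passage from bounds at time $\tau_0$ to bounds at time $\tau$.
\end{proof}

Suppose that all derivatives of $\sigma$ are subexponential. For bounded $\tau$, we have $d\to\infty$ as $\theta\to0$ in the support of $F$. So \eqref{Dj} shows that \emph{$F$ is $C^\infty$ up to $\theta=0$, where it vanishes to infinite order.} By Lemma \ref{traj}(a), the integral \eqref{moments} is taken over a set of measure at most $K$. After enlarging $R_j$, $k_j$ and $K_j$, we get
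\begin{equation}\label{DjT}
|D^j\cT\sigma|(\tau,x)\le R_j(\tau)+k_j(\tau)\sup e^{-d}\,\mathcal I_j ,
\end{equation}
where the supremum is over the relevant characteristics through $(\tau,x)$.

\begin{lemma}\label{weights}
If $\Lambda$ is large enough, there are continuous weights $M_j(\tau,x)$, $j\ge2$, with $M_2=2K_2e^{\Lambda x}$ and $M_j\ge2R_j$, such that each $\sup_xM_j$ is subexponential and the following holds. If $\sigma$ is admissible and $|D^j\sigma|\le M_j$ for all $j\ge2$, then $|D^j\cT\sigma|\le M_j$ for all $j\ge2$.
\end{lemma}

\begin{proof}
We choose the weights inductively, in the form
$$M_j=\tilde R_j(\tau)\,e^{\Lambda x+\Psi_j(\omega)},$$
where $\Psi_j$ is nondecreasing and $|\rd_\tau\log\tilde R_j|\le\frac14$. Along a characteristic,
$$\frac d{d\tau}\log M_j=\big(\rd_\tau\log\tilde R_j+x\,\rd_\tau\Lambda+\Lambda\gamma\big)+(\Lambda+\Psi_j')\,\dot\omega ,$$
and the first bracket is at most $\frac12$ in absolute value. By Lemma \ref{traj}(b), $\omega$ decreases as we move from $(\tau,x)$ towards $S$. So if $\tau'$ lies between $\tau$ and $\tau_0$ and $x'\le x(\tau')$, then
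\begin{equation}\label{W}
M_j(\tau',x')\le e^{d/2-\Lambda^*\min(1,\omega-\omega')}M_j(\tau,x).
\end{equation}
Here $\omega$ and $\omega'$ are the values at the two points, and by slowness we may take $\Lambda^*=\frac12\Lambda(\tau)+\inf_{[\omega-1,\omega]}\Psi_j'$.

Suppose that $|D^j\sigma|\le M_j$. By \eqref{W}, $e^{-d}\mathcal I_j\le(d+1)e^{-d/2}M_j$. Choose $T$, depending only on $k_j(\tau)$, so that this is at most $M_j/2k_j$ for $d\ge T$. For $d\le T$, Lemma \ref{traj}(b) gives $\omega-\omega'\ge e^{-3T}(\tau-\tau')^2/K$ along the characteristic. So by \eqref{W},
\begin{equation}\label{gain}
e^{-d}\mathcal I_j\le C\Big((Ke^{3T}/\Lambda^*)^{1/2}+(T+1)e^{-\Lambda^*}\Big)M_j .
\end{equation}
Thus the last term of \eqref{DjT} is at most $M_j/2$, provided that $\Lambda^*$ exceeds a threshold depending only on $k_j(\tau)$ and $K$.

When $k_j\le K_j$, this threshold is a constant $\Lambda_j$. We require that $\Lambda\ge2\Lambda_2$ for all $\nu$, and that $\Lambda\ge2\Lambda_j$ for $\nu\ge j$. For $j=2$ we then take $\tilde R_2=2K_2$ and $\Psi_2=0$.

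For $j\ge3$ we take $\tilde R_j(\tau)=2\sup_{\tau'\ge0}e^{-|\tau-\tau'|/4}R_j(\tau')$, which is subexponential. There is a $\tau_j\ge0$ such that $\Lambda/2$ exceeds the threshold for $\tau\ge\tau_j$. On $\mathcal D\cap\{\tau\le\tau_j\}$, the function $\omega$ is proper and bounded below. So we can choose $\Psi_j$, vanishing near $-\infty$, so steep that on this set $\Lambda^*$ exceeds the threshold and $M_j\ge2R_j$. Since $\omega\to-\infty$ as $\tau\to\infty$, and $e^{\Lambda\bar x}$ is subexponential, so is $\sup_xM_j$.
\end{proof}

\section{The Fixed Point}

Let $\mathcal B$ be the set of smooth $\sigma$ on $\mathcal D$ which vanish for $x\le\frac14$ and satisfy
$$|\sigma-\sigma_{\nu(\tau)}|\le\ep_0e^{\Lambda x},\qquad|D^j\sigma|\le M_j\quad(j\ge2).$$
This set is convex, and compact in $C^\infty_{\rm loc}(\mathcal D)$. To see that it is not empty, approximate $\sigma_\nu(x)$ by a smooth function of $(\nu,x)$ with the same $C^2$ bound in $x$, and take $K_2$ and $R_j$ large enough to bound its derivatives. On $[\tau,\tau+1]\times[0,\bar x(\tau)]$, interpolation gives
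$$|D(\sigma-\sigma_{\nu(\tau)})|\le K(\ep e^{\Lambda\bar x})^{1/2}.$$
So if $\ep$ is small, every $\sigma\in\mathcal B$ is admissible.

\begin{prop}\label{zero}
If $\Lambda$ is large and $\ep$ is small, then $|\cT\sigma-\sigma_{\nu(\tau)}|\le\ep_0e^{\Lambda x}$ for all $\sigma\in\mathcal B$.
\end{prop}

\begin{proof}
Fix a time $\tau_*$, and freeze $\nu=\nu(\tau_*)$ together with all constants and tolerances. Put $\theta_0=\ep_0^{3/2}$, and work in the window $|\tau-\tau_*|\le K\log(1/\theta_0)$. By slowness, in this window
$$|\sigma-\sigma_\nu|\le3\ep_0e^{\Lambda x},\qquad|\Pi(\nu(\tau),x)-\Pi_\nu(x)|+|\gamma(\nu(\tau))-\gamma|\le3\ep_0^2 .$$
Let $I=\int F\,dz$ and $J=I-I_\nu$. We integrate the equation $\mathcal WF=\mathsf cF$ in $z$, and use $|F|+|DF|\le K$ and $y\le2\ep_0^2$. This gives
\begin{equation}\label{J}
|(\rd_\tau+\mathcal U_\nu-\mathsf c_\nu)J|\le K\ep_0e^{\Lambda x}.
\end{equation}
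The function $z_0$, which depends on $\sigma$ in a nonlocal way, has disappeared in this integration. By \eqref{metric}, $|\theta_S-\theta_\nu|\le K\ep_0e^{\Lambda x}/\Lambda$. So \eqref{data} gives
\begin{equation}\label{J0}
|J|\le K\ep_0e^{\Lambda x}/\Lambda\qquad\text{on }\theta=\theta_\nu(x),\ \text{for $x$ near }\mathcal X_\nu .
\end{equation}

Define $b$ by \eqref{b} with the frozen profile. We claim that $\frac12\le b\le\frac35$ at every point with $\tau=\tau_*$, $\theta\ge\theta_0$ and $J\ne0$. This is clear on the support of $I_\nu$. On the support of $I$, follow a relevant characteristic to $S$, where $0.56\le b\le0.59$. By Lemma \ref{traj}(c), we stay in the window and in $\{\theta\ge\theta_0\}$. Along the way, $\dot x$ and $\dot\theta/\theta$ differ from their profile values by at most $K\ep$. So $|\frac d{d\tau}b^{-1}|\le K\ep\,\theta_0^{-1/2}$. The total change is at most $Ke^{\Lambda\bar x}\ep_0^{1/4}\log(1/\ep_0)$, which is small. This proves the claim.

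From such a point we integrate \eqref{J} along the profile orbit, up to the curve $\theta=\theta_\nu(x)$. Let $d$ be the time this takes. Since $\mathsf c_\nu\to2-4\alpha$ at $(x_*,0)$, the integrating factor from $\tau_*$ to $\tau'$ is at most $Ke^{-|\tau_*-\tau'|}$. The function $\omega=x-\gamma\tau$ decreases along the way, and obeys Lemma \ref{traj}(b). Since $\Lambda\gamma\le\frac18$, we obtain from \eqref{J} and \eqref{J0}
$$|J|\le K\ep_0e^{\Lambda x}\Big(\frac1\Lambda+\Big|\int e^{-|\tau_*-\tau'|/2-\Lambda(\omega-\omega')}\,d\tau'\Big|\Big).$$
The bracket is always at most $3$. For $d\le T$ it is at most $C(Ke^{3T}/\Lambda)^{1/2}$, as in \eqref{gain}. If $T$ is large, the points with $d\ge T$ have $\theta\le Ke^{-\alpha T}$. For $\theta\le\theta_0$ we just use $|J|\le K$. Integrating in $\theta$, we arrive at
$$|\cT\sigma-\sigma_\nu|\le K\ep_0e^{\Lambda x}\Big(e^{-\alpha T}+(Ke^{3T}/\Lambda)^{1/2}\Big)+K\ep_0^{3/2}.$$
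We choose $T$ large, then $\Lambda$ large, and then $\ep$ small.
\end{proof}

By Lemma \ref{weights} and Proposition \ref{zero}, $\cT$ maps $\mathcal B$ into itself. It is also continuous. Indeed, if $\sigma_i\to\sigma$ in $\mathcal B$, then $x_c$ converges by its uniqueness, and so $z_0$ and the flows converge. Hence $F_i\to F$ pointwise on $\{\theta>0\}$, and $\cT\sigma_i\to\cT\sigma$ pointwise. By compactness, the convergence is in $C^\infty_{\rm loc}$. The Schauder-Tychonoff theorem gives a fixed point. Restricting it to $\tau\ge0$, we obtain:

\begin{prop}\label{interior}
There is a $C^\infty$ solution of \eqref{char}--\eqref{fields} on $\{-1\le u<0,\ r\le\bar x|u|\}$, with $f\ge0$ and $\sigma\in\mathcal B$. On the support of $f$ we have $x\ge0.3$, $\theta\le K$ and $|z-z_0|\le K$.
\end{prop}

Since $\ep$ is small, this solution has $\chi>0$. For $x\ge\bar x/2$, the quantities $A+B+Q^2/r^2$, $\bg/x$ and $2m/r$ are at most $\frac1{10}$.

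\section{The Exterior Region}

From now on $C$ denotes an ordinary constant. Let $\bar r(u)=\bar x|u|/2$. By slowness, $\bar r$ decreases to $0$ and $|\bar r'|\ge\bar x/4$. Therefore
\begin{equation}\label{bdry}
\bg\le\tfrac15|\bar r'|,\qquad 2m/r\le\tfrac1{10}\qquad\text{on }r=\bar r(u).
\end{equation}
In particular, all characteristics cross this curve outward.

On the cone $u=-1$, multiply the density of Proposition \ref{interior} by a cutoff in $r$, equal to $1$ for $r\le\bar r(-1)$ and to $0$ near $r=2\bar r(-1)$ and beyond. This gives data as in Proposition \ref{local}. By Proposition \ref{mass}, $2m_r\le\frac1{10}$ for $r\ge\bar r(-1)$. So $2m/r\le\frac1{10}$ there, and $M=\sup_rm(-1,r)$ is finite.

\begin{prop}\label{exterior}
The solution with these data exists for $-1\le u<0$. It agrees with that of Proposition \ref{interior} for $r\le\bar r(u)$. For $r\ge\bar r(u)$ it satisfies
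\begin{equation}\label{extbound}
2m/r\le\tfrac18,\qquad\bg\le C|\bar r'|\,\bar r^{-1/3}.
\end{equation}
\end{prop}

\begin{proof}
The fields at radius $r$ depend only on $f$ at smaller radii, and no characteristic enters $\{r\le\bar r\}$. So Gronwall's inequality for the difference shows that the two solutions agree there.

\emph{Bounds on the metric.} Assume that $2m/r\le\frac14$ in $\{r\ge\bar r\}$ up to some time. By \eqref{fields},
$$\rd_r\log\bg\le\frac{2m}{r^2\chi}\le\frac1{3r},\qquad\text{so}\qquad\bg\le\tfrac15|\bar r'|\,(r/\bar r)^{1/3}.$$
From a point $(u,r)$ of this region, follow the ingoing ray to the past until it meets $r=\bar r$ or $u=-1$, at a radius $r_1$. Then
$$r_1-r=\frac12\int\bg\,du\le\frac1{10}\int_0^{r_1}(r_1/\bar r)^{1/3}\,d\bar r=\frac3{20}r_1 .$$
By Proposition \ref{mass}, $2m(u,r)\le r_1/10\le r/8$. This improves the assumption, which therefore holds throughout the existence interval. Following the rays back to $u=-1$, we also get $m\le M$. So $\rd_r\log\bg\le3M/r^2$, which we use for $r\ge\bar r(-1)$. This gives \eqref{extbound}.

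\emph{Bounds on the support.} Fix $u_1<0$, and consider times $u\le u_1$ and radii $r\ge\bar r(u)$. There $g$, $\bg$, $1/r$ and $f$ are bounded. So is $Q$, by conservation of the particle number, and so are $L$ and $N$ on the support. Characteristics enter this region with bounded $w$ and $1/w$. Let $w_+$ and $w_-$ be the largest and smallest values of $w$ on the support up to time $u$. Then
$$0\le g_r\le Cw_+^2,\qquad-C\big(1+\log(w_+/w_-)\big)\le\bg_r\le C .$$
By \eqref{char}, $\frac d{du}w^2\le C(1+w_+^2)$. So $w_+$ is bounded. Next,
$$\frac d{du}\frac Nw=-\frac Nw\Big(\frac{\bg_r}2+\frac{g_rN}{2w^2}+\frac{\bg N_r}{2N}\Big)+\frac{\ch Q}{r^2}(2v+\bg).$$
We have $2v+\bg>0$, $|N_r|\le2N/r$ and $|\ch Q|\le C_0$. Hence
$$\frac d{du}\Big(\frac Nw+\frac{2C_0}r\Big)\le C\Big(1+\frac Nw\Big)\big(1+\log(w_+/w_-)\big).$$
Since $N\ge\ms^2$, this is a logarithmic Gronwall inequality for $\sup N/w$. So $1/w_-$ is bounded. Then $v$ is bounded, and so is $r$ on the support. By Proposition \ref{local}, the solution continues up to $u_1$.
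\end{proof}

\section{Proof of Theorem \ref{main1}}

\emph{The initial data.} For $-1\le u\le-\frac12$, the density vanishes for $r\ge R_1$, say. The solution is Reissner-Nordstr\"om there, and we extend it as such to $u<-1$, $r\ge R_1$. A hypersurface $u=U(r)$ is spacelike if $-2/\bg<U'<0$. Choose such a $U$ with $U=-\frac12-r$ near $r=0$ and $U>-1$ on $[0,R_1+1]$, and with $U'=-1/\bg$ for large $r$. This hypersurface $\Sigma$ is smooth and diffeomorphic to $\R^3$, and it is a static Reissner-Nordstr\"om slice near infinity. The induced data are $C^\infty$ and $f$ has compact support. The region $\mathcal M=\{U(r)\le u<0\}$ is a future development of $\Sigma$. We have shown that $\chi>0$ on it. The outgoing cones are complete, since $\int g\,dr$ is an affine parameter on them.

\emph{Blow-up.} Let $\mathcal A_\tau$ be the interval of $x$ on which the profile $\nu(\tau)$ has $\frac14\le q\le1$. Its length is at least $1/K$. Since $\ep$ is small, on this interval $A$, $\iint\theta F$ and $\chi$ are at least $1/K$. All constants $K$ and $e^K$ are $|u|^{-o(1)}$, by slowness.

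The components of $T$ along the two radial null directions are non-negative. Therefore, if $T_\perp$ is the tangential pressure,
$$R_{\mu\nu}R^{\mu\nu}=64\pi^2T_{\mu\nu}T^{\mu\nu}\ge128\pi^2T_\perp^2,\qquad T_\perp\ge\frac1{8\pi r^2}\iint\theta F\,d\theta\,dz .$$
So $R_{\mu\nu}R^{\mu\nu}\ge|u|^{-4+o(1)}$ on $\mathcal A_\tau$. On the support of $f$ over $\mathcal A_\tau$ we have $p_0\ge w/K$ and $w=|u|^{-1+o(1)}$. Since $\int fw=A$, it follows that
$$\int\!\!\int p_0^\vartheta f\,dr\ge|u|^{1+o(1)}\,|u|^{-(\vartheta-1)+o(1)} .$$
This is the second statement of the theorem.

\emph{Maximality.} Suppose that $\mathcal M$ is a proper subset of another future development. Then some future directed timelike curve in $\mathcal M$ has an endpoint $o\notin\mathcal M$, and the causal past of $o$ is compact. If $u$ stayed away from $0$ along this curve, then $r\to\infty$. The ingoing rays through the curve would then meet $\Sigma$ in an unbounded set, which is impossible.

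So $u\to0$ along the curve, and the past of $o$ contains the whole centre. To the left of any point of $\mathcal A_\tau$ we have $x-\bg/2\le-1/K$. So the ingoing ray from that point reaches the centre while $u<0$. Hence the past of $o$ contains all the intervals $\mathcal A_\tau$ with $\tau$ large, on which the curvature is unbounded. This is a contradiction.

\emph{Null infinity.} On the cone $u=-\frac12$, the field $\rd_r$ is an affine generator for large $r$. The normalized ingoing null vector is $\underline L=g^{-1}(\rd_u-\frac12\bg\,\rd_r)$, and $\underline Lr=-\chi/2\le-\frac13$. By the Raychaudhuri equation, $r$ is a concave function of the affine parameter along the resulting geodesic. By \eqref{extbound}, the total decrease of $r$ along it is at most
$$C\int_{-1}^0|\bar r'|\,\bar r^{-1/3}\,du<\infty,$$
independently of the large starting radius. So the affine length is uniformly bounded. \qed

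\section{Proof of Theorem \ref{main2}}

Take the solution of Proposition \ref{exterior} with $\ch=0$ and $\ms=1$. Its Schwarzschild time slices are the curves $du/dr=-1/\bg$. Let $u=U_a(r)$ be the slice which leaves the centre at $u=-a$. Fix $R>0$ so small that $U_{1/2}>-1$ on $[0,2R]$. The slices are ordered, so the same holds for all $a\le\frac12$. By \eqref{bdry} they stay in $\{r<\bar r(u)\}$. Hence their parts with $R/2\le r\le2R$ lie in a fixed compact subset of $\{u<0\}$. This has two consequences:
\begin{itemize}
\item $2m/r\le1-\chi_0$ on these parts, for some $\chi_0>0$ independent of $a$;
\item the proper time $\Omega(a)$ along $r=R/2$, from the slice $a$ to the limit of the slices as $a\to0$, tends to $0$ with $a$.
\end{itemize}

Let $f_0$ be the density on the slice $a$, multiplied by a radial cutoff equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$. It belongs to $C_c^\infty$. The cutoff only decreases $m$, so $f_0$ satisfies the hypotheses of Theorem \ref{RRthm}. Suppose that the resulting solution exists on $[0,t_*]$, where $t_*=\chi_0R/4$.

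The field equations in Schwarzschild coordinates give $|m_t|\le e^{\mu-\lambda}m_r\le m_r$. So $m(t,r)\le m(0,r+t)$, and $2m/r\le1-\chi_0/2$ for $r\ge R/2$ and $t\le t_*$. The radial pressure is at most the energy density, so on this region
$$\mu_r\le\frac2{\chi_0}\Big(\frac m{r^2}+\frac{m_r}r\Big).$$
Since $m\le R$, we get $\mu(t,R/2)\ge-8/\chi_0$. Thus a proper time of at least $t_*e^{-8/\chi_0}$ elapses along $r=R/2$. We fix $a$ so small that $\Omega(a)$ is less than this number.

Now parametrize both solutions by proper time at the centre. The metric at radius $r$ then depends only on the density at smaller radii, and no characteristic enters the region $\{r\le R-t\}$. By Gronwall's inequality for the difference, the two solutions agree in this region as long as the central proper time is less than $a$. The region contains $\{r\le R/2,\ t\le t_*\}$. By the choice of $a$, the central proper time must therefore reach $a$ at some time $t_1\le t_*$.

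For $t<t_1$, the solution then contains the slices $a'\in(0,a]$ up to radius $R/2$. Along a slice, $d\log x/d\log r=1-x/\bg\ge\frac12$ as long as $\bg\ge2x$. So for small $a'$ the slice $a'$ crosses an interval $\mathcal A_\tau$ at a point with $|u|\le Ka'$, and $|u|\to0$ as $a'\to0$. There it carries particles with $p_0\ge|u|^{-1+o(1)}$. Hence the momentum support is unbounded on $[0,t_1)$. This contradicts the existence of the solution on $[0,t_*]$, and so $T\le t_*$. \qed

\end{document}
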